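\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amscd}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\CI}{\langle\mathcal{CI}\rangle}
\newcommand{\uE}{\underline E}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\eps}{\varepsilon}
\newcommand{\gt}{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Cl}{Cl}

\begin{document}

\title{Strong relative Novikov conjecture for groups without expanders}
\author{Claude}
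\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every countable group containing no weakly embedded expander has a $\gamma$-element. We deduce that the $\gamma$-reduced relative Baum--Connes assembly map is split injective for every homomorphism between two such groups.
\end{abstract}

\maketitle

\section{Introduction}

The Novikov conjecture predicts that the higher signatures of a closed oriented manifold depend only on its oriented homotopy type. Its relative version concerns manifolds with boundary, and the role of the fundamental group is then played by the homomorphism $\pi_1(\partial M)\to\pi_1(M)$. Tian, Xie and Yu \cite{TXY} proved a $C^*$-algebraic form of the relative conjecture when both groups embed coarsely into Hilbert space. The best known obstruction to such an embedding, due to Gromov \cite{Gr}, is the presence of an expander. We show that it is enough to exclude this one obstruction. No embedding needs to be assumed.

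We first recall the setting. For a countable discrete group $G$, let
\[
\mu_G\colon K_*^G(\uE G)\to K_*(C_r^*(G))
\]
be the Baum--Connes assembly map. A homomorphism $h\colon G\to\Gamma$ need not extend to the reduced group $C^*$-algebras. If $G$ has a $\gamma$-element, however, $h$ gives rise to an asymptotic morphism between them. Its mapping cone $C^*_\gamma(G,\Gamma)$ receives the relative assembly map of \cite{TXY},
\[
\mu_\gamma\colon K_*^{G,\Gamma}(\uE G,\uE\Gamma)\to K_*(C^*_\gamma(G,\Gamma)).
\]
The main theorem of \cite{TXY} says that $\mu_\gamma$ is injective when $G$ and $\Gamma$ embed coarsely into Hilbert space. That hypothesis supplies the $\gamma$-element of $G$, by a theorem of Tu \cite{Tu}, and the injectivity of $\mu_\Gamma$, by \cite{Yu,STY}. The main difficulty in weakening it is to find a $\gamma$-element, without which the relative algebra is not defined.

\begin{defn}\label{def:weak}
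Let $G$ be a countable group with a proper left-invariant metric. A \emph{weakly embedded expander} in $G$ is a sequence of finite graphs $V_n$, with uniformly bounded degrees and Cheeger constants bounded away from zero, together with uniformly Lipschitz maps $u_n\colon V_n\to G$ such that
\[
\max_{g\in G}|u_n^{-1}(g)|\,/\,|V_n|\longrightarrow0 .
\]
If there is none, we call $G$ \emph{expander-free}. This does not depend on the metric.
\end{defn}

\begin{thm}\label{thm:main}
Let $h\colon G\to\Gamma$ be a homomorphism between expander-free countable groups. Then $C^*_\gamma(G,\Gamma)$ is defined and $\mu_\gamma$ is split injective. More precisely, $\mu_\gamma$ is the inclusion of the first summand in a decomposition
\[
K_i(C^*_\gamma(G,\Gamma))\cong K_i^{G,\Gamma}(\uE G,\uE\Gamma)\oplus(\coker\mu_\Gamma)_{i+1}\oplus(\coker\mu_G)_i .
\]
\end{thm}

Most of the paper is devoted to the following statement about a single group.

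\begin{thm}\label{thm:gamma}
Every expander-free countable group has a $\gamma$-element. In particular, its Baum--Connes assembly map is split injective for all separable coefficients, and it satisfies the Novikov conjecture.
\end{thm}

Groups that embed coarsely into Hilbert space are expander-free. Arzhantseva and Tessera \cite{AT} showed that the converse fails for finitely generated groups. Theorem \ref{thm:main} therefore has a strictly weaker hypothesis than the main theorem of \cite{TXY}, as well as a stronger conclusion.

For a single group, the Hilbert space hypothesis has been relaxed in several ways. Injectivity of $\mu_G$ was proved by Kasparov and Yu \cite{KY} for groups that embed coarsely into a Banach space with Property (H), and by Deng \cite{De} for extensions of one coarsely embeddable group by another. The rational strong Novikov conjecture was proved by Gong, Wu and Yu \cite{GWY} for groups acting properly and isometrically on an admissible Hilbert--Hadamard space. Recently Tian and Yu \cite{TY} proved it for groups with a coarse embedding of finite complexity into an $\ell^2$-sum of Property (H) spaces. The methods of \cite{KY,GWY,TY} do not produce a $\gamma$-element. All these groups are expander-free (Proposition \ref{prop:examples}), so Theorem \ref{thm:gamma} gives integral split injectivity in each case. For Hilbert--Hadamard spaces, a coarse embedding suffices and admissibility is not needed. As far as we know, even the classical Novikov conjecture was open for expander-free groups.

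The key step is to find a substitute for an embedding. A coarse embedding $f$ into Hilbert space enters the usual proof through the maps $\phi_x(v)=v-f(x)$. They have degree one, they depend on $x$ in a controlled way, and $\phi_x$ and $\phi_y$ are never both small when $x$ and $y$ are far apart. We construct nonlinear maps with these three properties. The absence of expanders gives, for each probability measure on the group that is not concentrated, a slowly varying Euclidean map that spreads out this particular measure. We treat the measure as an extra variable, and we add to $\phi_x$ the defect in a fixed point equation for it (Proposition \ref{prop:onescale}). Families of proper Lipschitz maps were brought to the Novikov conjecture by Connes, Gromov and Moscovici \cite{CGM}. In the direction opposite to ours, it was shown in \cite{BG+} that expanders obstruct the degree one maps in Property (H).

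Section \ref{sec:pre} collects the results that we quote. Section \ref{sec:cuts} constructs the maps $\phi_x$, and Section \ref{sec:gamma} uses them to prove Theorem \ref{thm:gamma}. Section \ref{sec:rel} treats the relative assembly map. In Section \ref{sec:main} we prove Theorem \ref{thm:main} and give examples. We also show there that its analogue for maximal group $C^*$-algebras is false, although injectivity survives when $\ker h$ is a-T-menable.

\section{Preliminaries}\label{sec:pre}

This section fixes notation and records the known results used later.

\subsection{Expanders}
Every group is countable and carries a proper, left-invariant, integer-valued metric $d$. We write $|x|=d(e,x)$. Subsets of diameter at most $D$ have cardinality bounded in terms of $D$.

For a set $B$ of vertices in a graph $V$, let $\partial B$ be the set of edges with exactly one end in $B$. A finite graph is a \emph{$(k,c)$-expander} if its degrees are at most $k$ and $|\partial B|\ge c\min(|B|,|V\setminus B|)$ for all $B$. We use two standard facts; see \cite{HLW}.
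\begin{itemize}
\item[(E1)] There is $C=C(k,c)$ with the following property. If $F$ is a map of mean zero from a $(k,c)$-expander to a Hilbert space, and $F$ varies by at most $\eps$ along each edge, then the mean of $\|F\|^2$ is at most $C\eps^2$.
\item[(E2)] There are $k_0$ and $c_0\in(0,1]$ such that $(k_0,c_0)$-expanders exist with any prescribed number of vertices. (Collapse sets of at most four vertices in a Margulis graph.)
\end{itemize}

\subsection{$KK$-theory and $\gamma$-elements}
We write Kasparov products \cite{Ka} as compositions. Algebras appearing in $KK$-groups are separable, and their gradings are forgotten. Let $Y$ be a second countable, locally compact model of $\uE G$ \cite{KS}, and let
\[
p^*\colon KK^G(A,B)\to RKK^G(Y;A,B)
\]
be the functor given by tensoring with $C_0(Y)$. A $G$-$C^*$-algebra is \emph{proper} if it is a $G$-$C_0(Z)$-algebra for some locally compact proper $G$-space $Z$.

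\begin{defn}\label{def:gamma}
The group $G$ \emph{has a $\gamma$-element} if there are a proper $G$-$C^*$-algebra $\cA$ and classes $\eta\in KK^G(\C,\cA)$ and $\alpha\in KK^G(\cA,\C)$ such that $\gamma=\alpha\circ\eta$ satisfies $p^*\gamma=1$.
\end{defn}

Every finite subgroup $F$ fixes a point of $Y$, so $\gamma$ restricts to $1$ in $KK^F(\C,\C)$. This is the condition required in \cite{TXY}.

Let $\CI$ be the localizing subcategory of $KK^G$ generated by the algebras induced from finite subgroups.

\begin{thm}[Meyer--Nest \cite{MN}]\label{thm:MN}\leavevmode
\begin{enumerate}
\item Proper $G$-$C^*$-algebras belong to $\CI$.
\item If $A\in\CI$, then $p^*\colon KK^G(A,B)\to RKK^G(Y;A,B)$ is bijective for all $B$. Moreover, the reduced and maximal assembly maps with coefficients in $A$ are bijective.
\item If $f\in KK^G(A,B)$ is invertible in $KK^F$ for every finite subgroup $F$, then $p^*f$ is invertible.
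\end{enumerate}
\end{thm}

We also use the Milnor $\varprojlim^1$ sequence for $KK^F(\varinjlim A_m,\,\cdot\,)$ when $F$ is finite and the $A_m$ are nuclear \cite[Section 2]{MN}. The equivariant completely positive section that it requires exists by the Choi--Effros theorem and averaging over $F$.

\subsection{Bott homomorphisms}
We follow Higson, Kasparov and Trout \cite{HKT,HK}, allowing nonlinear maps as in \cite{KY}. Let $\cS=C_0(\R)$, graded by parity. For $a>0$ put $r_a(s)=(s+ia)^{-1}$. Each $r_a$ generates $\cS$ as a $C^*$-algebra.

Let $E$ be a finite-dimensional Hermitian space. Write $\Cl(E)$ for the complex Clifford algebra of the underlying Euclidean space, and $c$ for Clifford multiplication. Put
\[
\cB(E)=\cS\gt C_0(E,\Cl(E))\subset C_0(\R\times E,\Cl(\R\oplus E)),
\]
where an odd function $f\in\cS$ is sent to $f(s)c(1,0)$. Call $\phi\colon E\to E$ \emph{tame} if it is the sum of a positive definite linear map and a bounded continuous map. A tame map is proper, so functional calculus defines a graded $*$-homomorphism
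\[
\beta_\phi\colon\cS\to\cB(E),\qquad \beta_\phi(f)(s,v)=f\big(c(s,\phi(v))\big).
\]
It is nondegenerate.

\begin{lem}\label{lem:bott}
All maps below are tame.
\begin{enumerate}
\item For $\phi$ on $E$ and $\phi'$ on $E'$, the map $\beta_{\phi'}\gt1\colon\cB(E)\to\cB(E'\oplus E)$ satisfies $(\beta_{\phi'}\gt1)\circ\beta_\phi=\beta_{\phi'\oplus\phi}$.
\item For $\phi,\phi'$ on $E$, we have $\|\beta_\phi(r_a)-\beta_{\phi'}(r_a)\|\le a^{-2}\|\phi-\phi'\|_\infty$.
\item If $f$ is even, then $\beta_\phi(f)$ is the scalar function $f\big(\sqrt{s^2+\|\phi(v)\|^2}\big)$. In particular it is central.
\item If a finite group $F$ acts unitarily on $E$ and $\phi$ is equivariant, then $\beta_\phi$ is a $KK^F$-equivalence.
\end{enumerate}
\end{lem}

\begin{proof}
Statement (3) follows from $c(s,w)^2=s^2+\|w\|^2$. Statement (1) is then immediate on the generators $e^{-s^2}$ and $se^{-s^2}$, and (2) is the resolvent identity.

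For (4), the linear homotopy from $\phi$ to $\id$ is equivariant and proper, so we may take $\phi=\id$. We have $\Cl(E)=\mathrm{End}(\Lambda^*E)$, with an $F$-invariant grading operator $\epsilon$. This identifies $\cB(E)$ with $C_0(\R\times E,\mathrm{End}(\Lambda^*E))$ and $\beta_{\id}(f)$ with $f(s\epsilon+c(v))$. Up to Morita equivalence, $\beta_{\id}$ is therefore the suspension of the Bott class of $E$. That class is invertible by equivariant Bott periodicity.
\end{proof}

\section{Balanced cuts and maps of degree one}\label{sec:cuts}

In this section $G$ is expander-free. We construct the maps $\phi_x$ on finite subsets of $G$, with estimates that do not depend on the subset.

\subsection{Random balanced cuts}
Let $\pi$ be a probability measure on a finite set $S\subset G$. Call $\pi$ \emph{$D$-spread} if every set of diameter at most $D$ has measure at most $1/2$. Call $A\subset S$ \emph{balanced} if $1/4\le\pi(A)\le3/4$. We say that $A$ \emph{separates} two points if it contains exactly one of them.

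\begin{prop}\label{prop:cuts}
For all $r\ge1$ and $\eps\in(0,1)$ there is $D$ with the following property. For every finite $S\subset G$ and every $D$-spread $\pi$ on $S$, there is a random balanced subset of $S$ that separates each pair of points at distance at most $r$ with probability at most $\eps$.
\end{prop}

The proof combines three known devices: duality as in \cite{Os,Te}, the removal of sparse cuts as in \cite{Hu}, and the replacement of vertices by expanders \cite{HLW}. Related weighted expanders are studied in \cite{LSZ}.

\begin{proof}
Suppose that for some $r$ and $\eps$ there are counterexamples $(S,\pi)$ with $D$ arbitrarily large. Fix one, and join distinct points of $S$ by an edge when their distance is at most $r$. Balanced sets exist because the atoms of $\pi$ are at most $1/2$. By the minimax theorem there is a probability measure $\nu$ on the edges such that
\begin{equation}\label{eq:minimax}
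\nu(\partial A)>\eps\quad\text{for every balanced }A.
\end{equation}

\emph{Step 1: a weighted expander.} Put $m(x)=\pi(x)+\sum_{b\ni x}\nu(b)$, where $b$ runs over edges. Then $m(S)=3$. Put $\delta=\eps/3$. Let $U$ be maximal under inclusion among the sets with $\pi(U)\le3/4$ and $\nu(\partial U)\le\delta m(U)$; the empty set is one of them. By \eqref{eq:minimax}, $\pi(U)<1/4$.

Let $W=S\setminus U$. For $A\subset W$, let $\partial_WA$ be the set of edges from $A$ to $W\setminus A$. If $A\neq\emptyset$ and $\pi(A)\le1/2$, maximality gives
\[
\delta m(U)+\delta m(A)<\nu(\partial(U\cup A))\le\delta m(U)+\nu(\partial_WA),
\]
so that
\begin{equation}\label{eq:wexp}
\nu(\partial_WA)>\delta m(A).
\end{equation}
For any $A\subset W$, one of $A$ and $W\setminus A$ has $\pi$-measure at most $1/2$. Hence
\begin{equation}\label{eq:wexp2}
\nu(\partial_WA)\ge\delta\min\big(m(A),m(W\setminus A)\big).
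\end{equation}

\emph{Step 2: the weights are small.} Fix $x\in W$ and let $A_k=\{z\in W:d(x,z)\le kr\}$. If $2kr\le D$, then \eqref{eq:wexp} applies to $A_k$. Every edge in $\partial_WA_k$ has an end in $A_{k+1}\setminus A_k$, so $m(A_{k+1})\ge(1+\delta)m(A_k)$. Also $m(x)\ge\nu(\partial_WA_0)>0$. Therefore
\begin{equation}\label{eq:atoms}
0<m(x)\le3(1+\delta)^{-D/(2r)}.
\end{equation}

\emph{Step 3: removing the weights.} For a sufficiently large integer $M$, the numbers
\[
n_x=\lceil M\pi(x)\rceil+\sum_{b\ni x}\lceil M\nu(b)\rceil\qquad(x\in W)
\]
satisfy $Mm(x)\le n_x\le2Mm(x)$. By (E2), choose a $(k_0,c_0)$-expander $C_x$ with $n_x$ vertices. Let $V$ be the disjoint union of the $C_x$. For each edge $b=\{x,y\}\subset W$, add $\lceil M\nu(b)\rceil$ edges between $C_x$ and $C_y$, in such a way that no vertex lies on two added edges. The degrees of $V$ are at most $k_0+1$.

Given $B\subset V$, put
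\[
A=\{x\in W:|B\cap C_x|>n_x/2\},\qquad B'=\bigcup_{x\in A}C_x,\qquad t=|B\triangle B'|.
\]
The edges inside the graphs $C_x$ give $|\partial B|\ge c_0t$. The added edges are pairwise disjoint, so $|\partial B|\ge|\partial B'|-t$. By \eqref{eq:wexp2},
\[
|\partial B'|\ge M\nu(\partial_WA)\ge\tfrac\delta2\min(|B'|,|V\setminus B'|)\ge\tfrac\delta2\min(|B|,|V\setminus B|)-t.
\]
These three inequalities show that $V$ is a $(k_0+1,c_0\delta/6)$-expander.

The map $V\to G$ sending $C_x$ to $x$ is $r$-Lipschitz. Since $|V|\ge3M/4$, \eqref{eq:atoms} shows that its fibres have at most $8(1+\delta)^{-D/(2r)}|V|$ elements. Letting $D\to\infty$, we obtain a weakly embedded expander in $G$. This is a contradiction.
\end{proof}

\subsection{Maps of degree one}
The random cut above depends on $\pi$. The next proposition removes this dependence by making $\pi$ one of the variables.

\begin{prop}\label{prop:onescale}
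For all $r\ge1$ and $\eps\in(0,1)$ there is $D$ with the following property. For every finite $S\subset G$ there are a finite-dimensional Euclidean space $E$ and continuous maps $\phi_x\colon E\to E$ $(x\in S)$, with $\phi_x-\id$ bounded, such that at every point of $E$:
\begin{enumerate}
\item $\|\phi_x-\phi_y\|\le1$ for all $x,y\in S$;
\item $\|\phi_x-\phi_y\|\le\eps$ if $d(x,y)\le r$;
\item $\max(\|\phi_x\|,\|\phi_y\|)\ge1/4$ if $d(x,y)>D$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $D$ from Proposition \ref{prop:cuts} for $r$ and $\eps^2$. Let $P$ be the set of pairs $\{x,y\}\subset S$ with $d(x,y)>D$. If $P$ is empty, take $\phi_x=\id$. Otherwise let $\Delta\subset\R^P$ be the simplex of probability vectors. For $w\in\Delta$ put
\[
\pi_w=\sum_{\{x,y\}\in P}w_{\{x,y\}}\,\frac{\delta_x+\delta_y}2 .
\]
A set of diameter at most $D$ contains at most one point of each pair in $P$. So $\pi_w$ is $D$-spread.

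Let $K$ be the convex set of probability vectors $a=(a_A)_{A\subset S}$ under which each pair at distance at most $r$ is separated with probability at most $\eps^2$. The function
\[
\sigma(w,a)=\sum_{A\subset S}a_A\,\pi_w(A)\big(1-\pi_w(A)\big)
\]
is continuous in $w$ and affine in $a$. By Proposition \ref{prop:cuts}, for each $w\in\Delta$ some $a\in K$ has $\sigma(w,a)\ge3/16>1/9$. A partition of unity on $\Delta$ now gives a continuous map $a\colon\Delta\to K$ with $\sigma(w,a(w))>1/9$ for all $w$.

The map $w\mapsto w/\|w\|_1$ sends the closed set $\{w\ge0,\ \|w\|_1\ge1\}$ to $\Delta$. Extend it to a continuous map $\R^P\to\Delta$, written $w\mapsto\bar w$. Let $H$ be the Euclidean space with one coordinate for each subset of $S$, and define
\[
f_w(x)=\Big(\sqrt{a(\bar w)_A}\;1_A(x)\Big)_{A\subset S}\in H\qquad(w\in\R^P,\ x\in S).
\]
This is continuous in $w$. We have $\|f_w(x)\|\le1$ and $\|f_w(x)-f_w(y)\|\le1$, and the second norm is at most $\eps$ when $d(x,y)\le r$. The variance of $f_w$ with respect to $\pi_{\bar w}$ is $\sigma(\bar w,a(\bar w))$. Hence
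\begin{equation}\label{eq:var}
\int\|v-f_w(x)\|^2\,d\pi_{\bar w}(x)>\tfrac19\qquad\text{for all }v\in H,\ w\in\R^P.
\end{equation}

Choose a continuous $\tau\colon[0,\infty)\to[0,1]$ equal to $1$ on $[0,1/4]$ and to $0$ on $[1/3,\infty)$. For $b=\{x,y\}\in P$ put
\[
R_b(v,w)=\max\big(\|v-f_w(x)\|,\|v-f_w(y)\|\big).
\]
Define
\[
\omega(v,w)=\big(\tau(R_b(v,w))\big)_{b\in P}\in\R^P,\qquad Z=\big\{(v,w):\min_{b\in P}R_b(v,w)\le1/4\big\}.
\]

We claim that $w\ne\omega(v,w)$ for every $(v,w)\in Z$. Suppose equality holds. Then $w\ge0$ and some coordinate of $w$ equals $1$, so $\bar w=w/\|w\|_1$. Thus $\bar w$ is supported on pairs $b$ with $R_b(v,w)<1/3$. Every $x$ in the support of $\pi_{\bar w}$ then has $\|v-f_w(x)\|<1/3$. This contradicts \eqref{eq:var} and proves the claim.

The set $Z$ is closed, $v$ is bounded on $Z$, and $\omega$ is bounded. So the positive continuous function $\|w-\omega(v,w)\|$ is proper on $Z$, and hence is bounded away from zero there. Choose $L>0$ with $L\|w-\omega(v,w)\|\ge1/4$ on $Z$. On $E=H\oplus\R^P$ define
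\[
\phi_x(v,Lw)=\big(v-f_w(x),\;Lw-L\omega(v,w)\big).
\]
Then $\phi_x-\id$ is bounded. The second component does not depend on $x$, which gives (1) and (2). Property (3) follows from the second component when $(v,w)\in Z$, and from the first component otherwise.
\end{proof}

We now sum over scales, as one does for Hilbert space embeddings \cite{DG}.

\begin{prop}\label{prop:allscales}
There is a nondecreasing unbounded function $\rho\colon[0,\infty)\to[0,\infty)$ with the following property. For every finite $S\subset G$ there are a finite-dimensional Hermitian space $E$ and continuous maps $\phi_x\colon E\to E$ $(x\in S)$, with $\phi_x-\id$ bounded, such that for all $x,y\in S$ and $v\in E$,
\[
\|\phi_x(v)-\phi_y(v)\|\le d(x,y),\qquad\|\phi_x(v)\|^2+\|\phi_y(v)\|^2\ge\rho(d(x,y)).
\]
\end{prop}

\begin{proof}
For $m\ge1$, let $D_m\ge m$ be given by Proposition \ref{prop:onescale} with $r=m$ and $\eps=2^{-m}$. Put $\rho(t)=\frac1{16}\#\{m:D_m<t\}$. Given $S$, take the direct sum of the corresponding maps over $1\le m\le\operatorname{diam}S$. The lower bound is then immediate. If $d(x,y)=t\ge1$, we have
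\[
\|\phi_x(v)-\phi_y(v)\|^2\le(t-1)+\sum_{m\ge t}4^{-m}\le t^2 .
\]
Finally, add the identity map of $\R$ if necessary to make the dimension even, and choose an orthogonal complex structure.
\end{proof}

\section{The Bott map and the $\gamma$-element}\label{sec:gamma}

In this section we prove Theorem \ref{thm:gamma}. The group $G$ is again expander-free, and $\rho$ is the function from Proposition \ref{prop:allscales}.

\subsection{An equivariant family of maps}
Fix a $2$-Lipschitz function $\chi\colon[0,\infty)\to[0,1]$ that equals $1$ on $[1,4]$ and vanishes outside $(1/2,8)$. We first glue the finite families along dyadic annuli, a familiar device for embeddings of locally finite spaces.

\begin{lem}\label{lem:glue}
For $n\ge0$ and $x\in G$ there are finite-dimensional Hermitian spaces $E_n$, tame maps $\psi_n\colon E_n\to E_n$, and bounded continuous maps $\zeta_n(x)\colon E_n\to E_n$ such that:
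\begin{enumerate}
\item for each $x$, at most four of the $\zeta_n(x)$ are nonzero;
\item $\sum_n\|\zeta_n(x)-\zeta_n(x')\|_\infty^2\le50^2\,d(x,x')^2$;
\item for all $x,x'$ there is $n$ such that, everywhere on $E_n$,
\[
\|\psi_n+\zeta_n(x)\|^2+\|\psi_n+\zeta_n(x')\|^2\ge\rho\big(d(x,x')/2\big).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Apply Proposition \ref{prop:allscales} to $S_n=\{x:|x|\le2^{n+3}\}$ to obtain $E_n$ and $\phi_{n,x}$. The function $\theta_n(x)=\chi(2^{-n}(2+|x|))$ is $2^{1-n}$-Lipschitz and is supported in $S_n$. Put
\[
\psi_n=\phi_{n,e},\qquad\zeta_n(x)=\theta_n(x)(\phi_{n,x}-\phi_{n,e}),
\]
with $\zeta_n(x)=0$ for $x\notin S_n$. Then (1) holds. For $x,x'\in S_n$ we have
\[
\|\zeta_n(x)-\zeta_n(x')\|_\infty\le|\theta_n(x)-\theta_n(x')|\,|x|+\theta_n(x')\,d(x,x')\le17\,d(x,x').
\]
The same estimate holds if $x\in S_n$ and $x'\notin S_n$, since then $\theta_n(x')=0$. At most eight indices $n$ contribute, and $8\cdot17^2\le50^2$. This proves (2).

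For (3), assume $|x'|\le|x|$ and choose $m\ge1$ with $2^m\le2+|x|<2^{m+1}$. Then $\theta_{m-1}(x)=\theta_m(x)=1$. If $2+|x'|\ge2^{m-1}$, take $n=m-1$. Then $\theta_n(x')=1$, and the two maps in (3) are $\phi_{n,x}$ and $\phi_{n,x'}$. Otherwise take $n=m$. Then $\theta_n(x')=0$, the two maps are $\phi_{n,x}$ and $\phi_{n,e}$, and $|x|\ge d(x,x')/2$.
\end{proof}

Next we make the family equivariant over $Y$. Since $Y$ is proper, it has a locally finite partition of unity $(q_g)_{g\in G}$ with $q_g(y)=q_e(g^{-1}y)$. For $k\ge0$ and $s\in[0,1]$ put $w_k(s)=2^{-k/2}\chi(2^ks)$. For each $s$, only finitely many $w_k(s)$ are nonzero, and these have $2^{-k}<2s$. Therefore
\begin{equation}\label{eq:weights}
\sum_kw_k(s)^2\le4s .
\end{equation}
In particular, $s\mapsto(w_k(s))_k$ is continuous from $[0,1]$ to $\ell^2$, including at $s=0$.

Let $I=G\times\Z_{\ge0}\times\Z_{\ge0}$, with $G$ acting by left translation on the first factor. For $j=(g,n,k)\in I$, $y\in Y$ and $x\in G$, define
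\[
E_j=E_n,\qquad\psi_j=2^{-k/2}\psi_n,\qquad\xi_j(y,x)=w_k(q_g(y))\,\zeta_n(g^{-1}x).
\]
Let $\Xi$ be the space of finitely supported families $\xi=(\xi_j)_{j\in I}$ of bounded continuous maps $\xi_j\colon E_j\to E_j$. Give it the norm $\|\xi\|=(\sum_j\|\xi_j\|_\infty^2)^{1/2}$ and the action $(g\xi)_{gj}=\xi_j$. For finite $J\subset I$ write $E_J=\bigoplus_{j\in J}E_j$, and use the subscript $J$ in the same way for direct sums of maps.

\begin{lem}\label{lem:family}
The families $\xi(y,x)$ lie in $\Xi$ and depend continuously on $y$. Moreover:
\begin{enumerate}
\item $\xi(gy,gx)=g\,\xi(y,x)$;
\item $\|\xi(y,x)-\xi(y,x')\|\le100\,d(x,x')$;
\item for all $y,x,x'$ and all sufficiently large finite $J\subset I$, everywhere on $E_J$,
\[
\|\psi_J+\xi_J(y,x)\|^2+\|\psi_J+\xi_J(y,x')\|^2\ge\tfrac12\rho\big(d(x,x')/2\big).
\]
\end{enumerate}
\end{lem}

\begin{proof}
For fixed $x$, only finitely many pairs $(g,n)$ contribute near a given $y$. Finite support and continuity therefore follow from the corresponding properties of $(w_k)$. Statement (1) holds by construction. Statement (2) follows from Lemma \ref{lem:glue}(2), \eqref{eq:weights} and $\sum_gq_g(y)=1$.

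For (3), consider each $g$ with $q_g(y)>0$. Choose $k\ge0$ with $1\le2^kq_g(y)\le2$, and choose $n$ by Lemma \ref{lem:glue}(3) for the pair $g^{-1}x$, $g^{-1}x'$. For $j=(g,n,k)$ we have
\[
\psi_j+\xi_j(y,x)=2^{-k/2}\big(\psi_n+\zeta_n(g^{-1}x)\big),
\]
and likewise for $x'$. This index contributes at least $2^{-k}\rho(d(x,x')/2)$, and $2^{-k}\ge q_g(y)/2$. Now sum over $g$.
\end{proof}

\subsection{The proper algebra}
Define
\[
\cB=\varinjlim_J\cB(E_J),
\]
where $J$ runs over the finite subsets of $I$ and the connecting map for $J\subset J'$ is $\beta_{\psi_{J'\setminus J}}\gt1$. This is an inductive system by Lemma \ref{lem:bott}(1). The data $(E_j,\psi_j)$ are constant on orbits, so $G$ acts on $\cB$ by permuting the summands. Let
\[
\kappa\colon\cS=\cB(E_\emptyset)\to\cB
\]
be the canonical map. It is equivariant for the trivial action on $\cS$.

\begin{lem}\label{lem:kappa}
The class $p^*[\kappa]\in RKK^G(Y;\cS,\cB)$ is invertible.
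\end{lem}

\begin{proof}
Let $F\subset G$ be a finite subgroup. Exhaust $I$ by an increasing sequence of finite $F$-invariant sets $J_m$. By Lemma \ref{lem:bott}(4), each map $\cS\to\cB(E_{J_m})$ is a $KK^F$-equivalence. Hence so are the connecting maps. The algebras are nuclear, so the Milnor sequence shows that $\kappa^*\colon KK^F(\cB,B)\to KK^F(\cS,B)$ is bijective for every $B$. Thus $\kappa$ is a $KK^F$-equivalence, and Theorem \ref{thm:MN}(3) applies.
\end{proof}

For $\xi\in\Xi$, let $\beta^\xi\colon\cS\to\cB$ be given by $\beta_{\psi_J+\xi_J}$ for any finite $J$ containing the support of $\xi$. By Lemma \ref{lem:bott}, it does not depend on $J$, and
\begin{equation}\label{eq:resolvent}
\beta^0=\kappa,\qquad g\circ\beta^\xi=\beta^{g\xi},\qquad\|\beta^\xi(r_a)-\beta^{\xi'}(r_a)\|\le a^{-2}\|\xi-\xi'\|.
\end{equation}
It follows that $\beta^\xi(f)$ is continuous in $\xi$ for every $f\in\cS$. For $x\in G$ we may therefore define a $*$-homomorphism
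\[
\beta_x\colon\cS\to C_b(Y,\cB),\qquad\beta_x(f)(y)=\beta^{\xi(y,x)}(f).
\]
For the diagonal action on $C_b(Y,\cB)$, Lemma \ref{lem:family} gives
\begin{equation}\label{eq:betax}
g\circ\beta_x=\beta_{gx},\qquad\|\beta_x(r_a)-\beta_{x'}(r_a)\|\le100\,a^{-2}d(x,x').
\end{equation}
Let $\cA_1\subset C_b(Y,\cB)$ be the $C^*$-algebra generated by the images of all the $\beta_x$. It is separable and $G$-invariant. Algebras generated by Bott homomorphisms appear in \cite{GWY}, and bounded functions over a model of $\uE G$ are used in \cite{TY}. In our situation the ambient algebra $\cB$ also satisfies Lemma \ref{lem:kappa}, and this will supply the Dirac element.

\begin{lem}\label{lem:proper}
The $G$-$C^*$-algebra $\cA_1$ is proper.
\end{lem}

\begin{proof}
By Lemma \ref{lem:bott}(3), the elements $\beta_x(f)$ with $f$ even generate a central $G$-invariant subalgebra $C_0(Z)$ of $\cA_1$. Since $\cS$ has an approximate unit of even functions, $C_0(Z)\cA_1$ is dense in $\cA_1$. It remains to show that $G$ acts properly on $Z$.

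Let $f_R(s)=\max(R-|s|,0)$, and let $U_{x,R}\subset Z$ be the open set where $\beta_x(f_R)\ne0$. These sets increase with $R$, cover $Z$, and satisfy $gU_{x,R}=U_{gx,R}$. By Lemmas \ref{lem:bott}(3) and \ref{lem:family}(3),
\[
\beta_x(f_R)\,\beta_{x'}(f_R)=0\qquad\text{whenever }\rho\big(d(x,x')/2\big)\ge4R^2 .
\]
For such $x,x'$ the sets $U_{x,R}$ and $U_{x',R}$ are disjoint. Any compact set $K\subset Z$ is covered by finitely many $U_{x,R}$ with a common $R$. Hence $gK\cap K=\emptyset$ for all but finitely many $g$.
\end{proof}

\subsection{The dual Dirac and Dirac elements}
Put $\Sigma=C_0(0,\infty)$ and $\cA=\Sigma\otimes\cA_1$. This algebra is proper by Lemma \ref{lem:proper}.

\begin{proof}[Proof of Theorem \ref{thm:gamma}]
A multiplier $V$ of a $G$-$C^*$-algebra $B$ defines a class $[V]\in KK^G(\C,B)$ if $1-V^*V$, $1-VV^*$ and all $gV-V$ lie in $B$. Consider the function
\[
V_0(t,s)=\frac{s+i(1-t)}{s+i(1+t)}=1-2it\,r_{1+t}(s)\qquad(t>0,\ s\in\R).
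\]
The function $1-|V_0|^2=4t/(s^2+(1+t)^2)$ lies in $\Sigma\otimes\cS$. Moreover $V_0$ has exactly one zero, and it is nondegenerate. So $\eta_0=[V_0]$ is a Bott generator, and it is invertible in $KK^G(\C,\Sigma\otimes\cS)$.

Define a normal multiplier of $\cA$ by
\[
V(t)=1-2it\,\beta_e(r_{1+t}).
\]
Then $1-V^*V=(1\otimes\beta_e)(1-|V_0|^2)$ lies in $\cA$. By \eqref{eq:betax},
\[
\|gV(t)-V(t)\|\le\frac{200\,|g|\,t}{(1+t)^2},
\]
which tends to zero at both ends of $(0,\infty)$. We obtain a class $\eta=[V]\in KK^G(\C,\cA)$.

Evaluation on the diagonal,
\[
\ev\colon C_0(Y)\otimes\cA\to C_0(Y,\Sigma\otimes\cB),\qquad\ev(u\otimes f\otimes a)(y)=u(y)\,f\otimes a(y),
\]
is an equivariant $C_0(Y)$-linear $*$-homomorphism. It is nondegenerate because each $\beta^\xi$ is. It defines a class $[\ev]\in RKK^G(Y;\cA,\Sigma\otimes\cB)$.

Put $\eta_1=[1\otimes\kappa]\circ\eta_0\in KK^G(\C,\Sigma\otimes\cB)$. The classes $[\ev]\circ p^*\eta$ and $p^*\eta_1$ are represented by the multipliers
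\[
(y,t)\mapsto1-2it\,\beta^{\xi(y,e)}(r_{1+t})\qquad\text{and}\qquad(y,t)\mapsto1-2it\,\beta^0(r_{1+t}).
\]
By \eqref{eq:resolvent}, their difference is norm continuous and has norm at most
\[
2t\,\|\xi(y,e)\|/(1+t)^2 .
\]
Since $\|\xi(y,e)\|$ is bounded on compact subsets of $Y$, the product of this difference with any $u\in C_0(Y)$ lies in $C_0(Y,\Sigma\otimes\cB)$. The two cycles are thus locally compact perturbations of one another, and
\[
[\ev]\circ p^*\eta=p^*\eta_1 .
\]

By Lemma \ref{lem:kappa}, $p^*\eta_1$ is invertible. Since $\cA$ is proper, Theorem \ref{thm:MN} gives a class $\alpha\in KK^G(\cA,\C)$ with
\[
p^*\alpha=(p^*\eta_1)^{-1}\circ[\ev].
\]
Then $p^*(\alpha\circ\eta)=1$, so $G$ has a $\gamma$-element.

The remaining assertions follow by Kasparov's argument. Let $j_r$ denote reduced descent. For any separable $G$-$C^*$-algebra $B$, the assembly map with coefficients in the proper algebra $\cA\otimes B$ is bijective. Since $p^*\gamma=1$, the class $\gamma$ acts as the identity on $K_*^G(\uE G;B)$. Hence
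\begin{equation}\label{eq:retraction}
(\alpha\otimes1)_*\circ(\mu_G^{\cA\otimes B})^{-1}\circ j_r(\eta\otimes1)_*
\end{equation}
is a left inverse of the assembly map with coefficients in $B$.
\end{proof}

\section{Relative $\gamma$-reduced algebras and the relative assembly map}\label{sec:rel}

In this section $h\colon G\to\Gamma$ is any homomorphism, and $G$ has a $\gamma$-element given by $(\cA,\eta,\alpha)$. We refine the injectivity criterion of \cite[Theorem 6.1]{TXY} to a splitting.

The quotient map $\lambda_\cA\colon\cA\rtimes_{\max}G\to\cA\rtimes_rG$ is an isomorphism, since $\cA$ is proper. Let $\bar h\colon C^*_{\max}(G)\to C_r^*(\Gamma)$ be induced by $h$. Following \cite[Section 3]{TXY}, let
\[
h_\gamma\colon C_0(\R^2)\otimes C_r^*(G)\dashrightarrow B:=C_r^*(\Gamma)\otimes\mathcal K
\]
be a uniformly continuous asymptotic morphism representing the class
\begin{equation}\label{eq:hgamma}
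[h_\gamma]=[\bar h]\circ j_{\max}(\alpha)\circ[\lambda_\cA]^{-1}\circ j_r(\eta).
\end{equation}
Write $T$ for the algebra of bounded uniformly continuous functions $[1,\infty)\to B$, and put $\mathfrak A(B)=T/C_0([1,\infty),B)$. Then $h_\gamma$ is a $*$-homomorphism into $\mathfrak A(B)$, and $C^*_\gamma(G,\Gamma)$ is its mapping cone. The quotient map $T\to\mathfrak A(B)$ and the evaluation $T\to B$ at $1$ both induce isomorphisms in $K$-theory \cite[Section 2.2]{TXY}.

Abbreviate the equivariant $K$-homology groups to $K_i^G$, $K_i^\Gamma$ and $K_i^{G,\Gamma}$. The map $\mu_\gamma$ of \cite[Section 4]{TXY} is induced by a map of mapping cones. It therefore fits into a commutative diagram of long exact sequences, of which one period is
\begin{equation}\label{eq:ladder}
\begin{CD}
K^\Gamma_{i+1}@>\imath>>K_i^{G,\Gamma}@>\partial>>K_i^G@>h_*>>K_i^\Gamma\\
@V\mu_\Gamma VV@V\mu_\gamma VV@V\mu_GVV@V\mu_\Gamma VV\\
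K_{i+1}(C_r^*\Gamma)@>\imath>>K_i(C^*_\gamma(G,\Gamma))@>\partial>>K_i(C_r^*G)@>(h_\gamma)_*>>K_i(C_r^*\Gamma).
\end{CD}
\end{equation}
We use nothing else about $\mu_\gamma$.

Let $s_G$ be the left inverse \eqref{eq:retraction} of $\mu_G$, and put $N_*^G=\ker s_G\cong\coker\mu_G$. The assembly maps are natural in the coefficients, and the maximal one is also natural in the group \cite{MV}. This gives
\begin{equation}\label{eq:natural}
\mu_G\circ s_G=j_r(\gamma)_*,\qquad(h_\gamma)_*=\mu_\Gamma\circ h_*\circ s_G .
\end{equation}

\begin{lem}\label{lem:lift}
There is a homomorphism $\ell\colon N_i^G\to K_i(C^*_\gamma(G,\Gamma))$ with $\partial\ell(u)=u$ for all $u\in N_i^G$.
\end{lem}

\begin{proof}
We first replace the cone by a separable one. Put $A=C_0(\R^2)\otimes C_r^*(G)$ and
\[
A'=\{(a,f)\in A\oplus T:[f]=h_\gamma(a)\}.
\]
The projection $A'\to A$ is surjective with kernel $C_0([1,\infty),B)$, which is contractible. So $A'$ is separable and the projection is an $E$-equivalence. Under this equivalence, the $*$-homomorphism $k\colon A'\to B$ given by $k(a,f)=f(1)$ represents $[h_\gamma]$. Indeed, $f(1+s(t-1))$ for $s\in[0,1]$ is a homotopy between them. The cone of the projection $A'\to T$ maps both to $C^*_\gamma(G,\Gamma)$ and to the cone $C_k$ of $k$. By the five lemma, these maps identify the lower row of \eqref{eq:ladder} with the $K$-theory sequence of $C_k$.

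Since $p^*\gamma=1$ and $\cA$ is proper, Theorem \ref{thm:MN} gives $\gamma\otimes1_\cA=1_\cA$. Hence $\eta\circ\gamma=(\gamma\otimes1_\cA)\circ\eta=\eta$. By \eqref{eq:hgamma},
\[
[h_\gamma]\circ(1-j_r(\gamma))=0 .
\]
The Puppe sequence in $E$-theory now shows that $1-j_r(\gamma)$ lifts to $E(C_r^*(G),C_k)$. Let $\ell$ be the induced map on $K$-theory, restricted to $N_i^G$. It has the required property because $j_r(\gamma)_*$ vanishes on $N_i^G$, by \eqref{eq:natural}.
\end{proof}

\begin{prop}\label{prop:relative}
We have $\ker\mu_\gamma=\imath(\ker\mu_\Gamma)$. If $\mu_\Gamma$ has a left inverse with kernel $N_*^\Gamma$, then the map
\[
K_i^{G,\Gamma}\oplus N^\Gamma_{i+1}\oplus N_i^G\to K_i(C^*_\gamma(G,\Gamma)),\qquad(z,v,u)\mapsto\mu_\gamma(z)+\imath(v)+\ell(u),
\]
is an isomorphism.
\end{prop}

\begin{proof}
Clearly $\imath(\ker\mu_\Gamma)\subset\ker\mu_\gamma$. Conversely, suppose $\mu_\gamma(z)=0$. Since $\mu_G$ is injective, $z=\imath(w)$ for some $w$. By exactness and \eqref{eq:natural}, $\mu_\Gamma(w)=\mu_\Gamma h_*s_G(u)$ for some $u$. Then $w-h_*s_G(u)$ lies in $\ker\mu_\Gamma$ and is mapped to $z$ by $\imath$.

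For the second assertion, form the direct sum of the upper row of \eqref{eq:ladder} with the identity maps of the groups $N_*^\Gamma$ and $N_*^G$. This gives the long exact sequence
\[
\cdots\to K^\Gamma_{i+1}\oplus N^\Gamma_{i+1}\to K_i^{G,\Gamma}\oplus N^\Gamma_{i+1}\oplus N_i^G\to K_i^G\oplus N_i^G\xrightarrow{h_*\oplus0}K_i^\Gamma\oplus N_i^\Gamma\to\cdots.
\]
Map it to the lower row, using the stated map on the relative terms and the sum of assembly and inclusion on the other terms. The diagram commutes by Lemma \ref{lem:lift} and \eqref{eq:natural}. The maps on the other terms are isomorphisms, so the five lemma applies.
\end{proof}

\section{Main results}\label{sec:main}

We now prove the main theorem and describe its scope.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:gamma}, $G$ has a $\gamma$-element and $\mu_\Gamma$ has a left inverse. Now apply Proposition \ref{prop:relative}.
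\end{proof}

\begin{rmk}
Some hypothesis on $\Gamma$ is needed. For trivial $G$, the image of $h_*$ meets $\ker\mu_\Gamma$ trivially, as one sees by applying the canonical trace. Proposition \ref{prop:relative} then gives $\ker\mu_\gamma\cong\ker\mu_\Gamma$. A group with $\ker\mu_\Gamma\ne0$ is constructed in the recent preprint \cite{OAI}.
\end{rmk}

\subsection{Examples}
A \emph{Hilbert--Hadamard space} is a complete CAT(0) space whose tangent cones embed isometrically into Hilbert spaces \cite{GWY}. A Banach space has \emph{rational Property (H)} if it is the closure of an increasing union of finite-dimensional subspaces $X_n$ with the following property. There is a uniformly continuous map $\psi$ from the unit sphere of $\bigcup X_n$ to a Hilbert sphere that sends the sphere of each $X_n$, with nonzero degree, to the sphere of a subspace of the same dimension. Property (H) is the case of degree one \cite{KY}.

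\begin{prop}\label{prop:examples}
A countable group $G$ is expander-free in each of the following cases:
\begin{enumerate}
\item $G$ embeds coarsely into a Hilbert--Hadamard space;
\item $G$ embeds coarsely into a Banach space with rational Property (H);
\item $G$ has a coarse embedding of finite complexity in the sense of \cite{TY};
\item $G$ has a normal subgroup $N$ such that $N$ and $G/N$ are expander-free.
\end{enumerate}
Theorems \ref{thm:main} and \ref{thm:gamma} therefore apply to all these groups.
\end{prop}

The arguments are of a known kind: compare \cite{IN} for (1), \cite{BG+} for (2), and \cite{AT} for (4).

\begin{proof}
In the first three cases we verify the following condition.
\begin{itemize}
\item[$(*)$] For all $r,\eps>0$ there is $D$ such that, for every probability measure $\pi$ on a finite set $S\subset G$, there is a map $F$ from $S$ to a Hilbert space with these properties: $\int F\,d\pi=0$; $\|F(x)-F(y)\|\le\eps$ when $d(x,y)\le r$; and $\{x:\|F(x)\|<1\}$ has diameter at most $D$.
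\end{itemize}
This suffices. Indeed, let $u\colon V\to G$ be an $r$-Lipschitz map from a $(k,c)$-expander. Apply $(*)$ to the image of the uniform measure, with $C(k,c)\eps^2\le1/2$. By (E1), at least half of $V$ is mapped into a set of diameter at most $D$. So some fibre of $u$ contains a definite proportion of $V$. Below, $f$ denotes the given embedding.

(1) Let $b$ be the barycentre of $f_*\pi$. Embed the tangent cone at $b$ in a Hilbert space, with its apex at $0$. The map $\log_b$ is $1$-Lipschitz and preserves the distance to $b$. The first variation formula gives $\int\langle\log_bf(x),\log_bf(y)\rangle\,d\pi(x)\le0$ for every $y$. Integrating over $y$ shows that $\int\log_bf\,d\pi=0$. Take $F=R^{-1}\log_b\circ f$, with $R$ large in terms of $r$ and $\eps$.

(2) After moving each point by at most $1$, we may assume that $f(S)\subset X_n$. The map $\Psi(a)=\min(1,\|a\|)\,\psi(a/\|a\|)$, with $\Psi(0)=0$, is uniformly continuous. For $v\in X_n$ put $F_v(x)=\Psi((v-f(x))/R)$. If $R$ is large in terms of $r$ and $\eps$, every $F_v$ has the last two properties in $(*)$. On large spheres in $X_n$, the map $v\mapsto\int F_v\,d\pi$ is uniformly close to $\psi(v/\|v\|)$, which has nonzero degree. So it vanishes at some $v$, and we take $F=F_v$.

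(3) Here $f=(f_p)_{p\ge1}$ takes values in an $\ell^2$-sum of Property (H) spaces with sphere maps $\psi_p$. Finite complexity provides $p_0$ such that $\psi_p$ is $L_p$-Lipschitz for $p>p_0$, and such that
\[
\sup_{d(x,y)\le r}\ \sum_{p>p_0}(L_p+1)^2\|f_p(x)-f_p(y)\|^2<\infty\qquad\text{for each }r.
\]
Given $S$, keep a finite number of coordinates, enough that distances in $f(S)$ drop by at most $1$. Move these coordinates into the finite-dimensional subspaces by arbitrarily small perturbations. Apply the construction of (2) to each coordinate, with a common $R$, and take the direct sum. For $p>p_0$, use the $(2L_p+1)$-Lipschitz map $\|a\|\psi_p(a/\|a\|)$ in place of $\Psi$. The displayed bound lets us choose $R$ independently of $S$, so $(*)$ holds.

(4) Suppose that $r$-Lipschitz maps $u_n\colon V_n\to G$ weakly embed a sequence of $(k,c)$-expanders. Their projections to $G/N$ do not form a weak embedding. After translating and passing to a subsequence, $u_n^{-1}(N)$ therefore contains a fixed positive proportion of $V_n$. Fix $0<\eps<\min(1/2,c/(16k))$. By expansion there is $R$ such that $V_n'=\{z:d(u_n(z),N)\le R\}$ has at least $(1-\eps)|V_n|$ elements for every $n$.

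Choose $u_n'\colon V_n'\to N$ within distance $R$ of $u_n$. The atoms of the image of the uniform measure under $u'_n$ tend to zero, so this measure is eventually $D$-spread for any given $D$. Apply Proposition \ref{prop:cuts} to $N$, with the constants $r+2R$ and $\eps$. For large $n$ it yields a balanced set whose preimage $B\subset V_n'$ cuts at most $\eps k|V_n|$ edges inside $V_n'$. Hence $|\partial B|\le2\eps k|V_n|<c|V_n|/8$. But $B$ and its complement each have at least $|V_n|/8$ elements, a contradiction.
\end{proof}

\begin{rmk}
The conclusion of Proposition \ref{prop:allscales} also implies $(*)$. Take $F(x)=R^{-1}\phi_x(v)$, where $v$ is a zero of $\int\phi_x\,d\pi(x)$; such a zero exists by Brouwer's theorem. So the maps on which our construction rests exist exactly when $G$ is expander-free.
\end{rmk}

\subsection{The maximal relative assembly map}
Let $C^*_{\max}(G,\Gamma)$ be the mapping cone of $h\colon C^*_{\max}(G)\to C^*_{\max}(\Gamma)$, and let $\mu_{\max}$ be its relative assembly map. It fits into the maximal version of \eqref{eq:ladder}. This is the map through which Deng, Tian, Xie and Yu \cite{DTXY} obtain the homotopy invariance of relative higher signatures; we do not claim that consequence for $\mu_\gamma$. They prove that $\mu_{\max}$ is injective if $\ker h$ is a-T-menable and $\Gamma$ embeds coarsely into Hilbert space. Theorem \ref{thm:gamma} extends this result as well. Kubota \cite{Ku} makes a similar use of the $\gamma$-element of $\Gamma$.

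\begin{thm}
If $\Gamma$ is expander-free and $\ker h$ is a-T-menable, then $\mu_{\max}$ is injective.
\end{thm}

\begin{proof}
In this proof all assembly maps and descents are maximal. The groups $\ker h$ and $h(G)$ are expander-free, so $G$ is too, by Proposition \ref{prop:examples}. By Theorem \ref{thm:gamma}, $\mu_G$ and $\mu_\Gamma$ are injective. A diagram chase reduces the theorem to the following statement: if $\mu_\Gamma(w)=h_*(u)$ with $u\in K_*(C^*_{\max}(G))$, then $w\in h_*(K_*^G)$.

Let $(\cA,\eta,\alpha)$ give a $\gamma$-element of $\Gamma$. The pullback along $h$ of an algebra induced from a finite subgroup of $\Gamma$ is a direct sum of algebras induced from groups $h^{-1}(F)$ with $F$ finite. These groups contain $\ker h$ with finite index, so they are a-T-menable. For a-T-menable groups $\CI$ is the whole Kasparov category, and induction preserves $\CI$ \cite{HK,MN}. The functor $h^*$ preserves exact triangles and direct sums. Hence $h^*\cA\in\CI$.

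The class $h^*\gamma$ factors through $h^*\cA$. By Theorem \ref{thm:MN}(2), it follows that $j(h^*\gamma)_*(u)=\mu_G(z)$ for some $z$. Then
\[
\mu_\Gamma(w)=j(\gamma)_*\mu_\Gamma(w)=j(\gamma)_*h_*(u)=h_*j(h^*\gamma)_*(u)=\mu_\Gamma(h_*z).
\]
So $w=h_*z$.
\end{proof}

The condition on the kernel cannot simply be omitted. In particular, Theorem \ref{thm:main} becomes false for $C^*_{\max}(G,\Gamma)$, even when both groups embed coarsely into Hilbert space.

\begin{prop}
There are a torsion-free hyperbolic group $G$ and a surjection $h\colon G\to\Z^3$ for which $\mu_{\max}$ is not rationally injective.
\end{prop}

\begin{proof}
By Ollivier and Wise \cite{OW}, every finitely presented group is the quotient of a torsion-free hyperbolic group with a two-dimensional classifying space by a normal subgroup with property (T). Write $\Z^3=G/N$ in this way. The Kazhdan projection $e_N$ of $N$ is central in $C^*_{\max}(G)$, and $h(e_N)=1$. The map $g\mapsto e_Ng$ factors through $G/N$, so it defines a $*$-homomorphic section of $C^*_{\max}(G)\to C^*_{\max}(\Z^3)$. Hence $\imath=0$ in the lower row of the maximal diagram, and $\mu_{\max}\circ\imath=0$.

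On the other hand, $H_3(BG;\mathbb Q)=0$. By the Chern character, no nonzero multiple of the fundamental class $[T^3]\in K_1(B\Z^3)$ comes from $K_1(BG)$. So $\imath[T^3]$ is an element of infinite order in $\ker\mu_{\max}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AT} G. Arzhantseva and R. Tessera, \emph{Admitting a coarse embedding is not preserved under group extensions}, Int. Math. Res. Not. (2019); arXiv:1605.01192.

\bibitem{BG+} B. M. Braga, C. Gartland, G. Lancien, P. Motakis, E. Perneck\'a and Th. Schlumprecht, \emph{Expanders prevent Property (H)}, arXiv:2609.22416.

\bibitem{CGM} A. Connes, M. Gromov and H. Moscovici, \emph{Group cohomology with Lipschitz control and higher signatures}, Geom. Funct. Anal. 3 (1993).

\bibitem{DG} M. Dadarlat and E. Guentner, \emph{Constructions preserving Hilbert space uniform embeddability of discrete groups}, Trans. Amer. Math. Soc. 355 (2003).

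\bibitem{De} J. Deng, \emph{The Novikov conjecture and extensions of coarsely embeddable groups}, arXiv:1910.05381.

\bibitem{DTXY} J. Deng, G. Tian, Z. Xie and G. Yu, \emph{$K$-theory of relative group $C^*$-algebras and the relative Novikov conjecture}, arXiv:2110.10859.

\bibitem{GWY} S. Gong, J. Wu and G. Yu, \emph{The Novikov conjecture, the group of volume preserving diffeomorphisms and Hilbert--Hadamard spaces}, Geom. Funct. Anal. 31 (2021).

\bibitem{Gr} M. Gromov, \emph{Random walk in random groups}, Geom. Funct. Anal. 13 (2003).

\bibitem{HK} N. Higson and G. Kasparov, \emph{$E$-theory and $KK$-theory for groups which act properly and isometrically on Hilbert space}, Invent. Math. 144 (2001).

\bibitem{HKT} N. Higson, G. Kasparov and J. Trout, \emph{A Bott periodicity theorem for infinite dimensional Euclidean space}, Adv. Math. 135 (1998).

\bibitem{HLW} S. Hoory, N. Linial and A. Wigderson, \emph{Expander graphs and their applications}, Bull. Amer. Math. Soc. 43 (2006).

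\bibitem{Hu} D. Hume, \emph{A continuum of expanders}, Fund. Math. 238 (2017).

\bibitem{IN} H. Izeki and S. Nayatani, \emph{Combinatorial harmonic maps and discrete-group actions on Hadamard spaces}, Geom. Dedicata 114 (2005).

\bibitem{Ka} G. Kasparov, \emph{Equivariant $KK$-theory and the Novikov conjecture}, Invent. Math. 91 (1988).

\bibitem{KS} G. Kasparov and G. Skandalis, \emph{Groups acting properly on ``bolic'' spaces and the Novikov conjecture}, Ann. of Math. 158 (2003).

\bibitem{KY} G. Kasparov and G. Yu, \emph{The Novikov conjecture and geometry of Banach spaces}, Geom. Topol. 16 (2012).

\bibitem{Ku} Y. Kubota, \emph{The relative Mishchenko--Fomenko higher index and almost flat bundles I}, J. Noncommut. Geom. 14 (2020).

\bibitem{LSZ} K. Li, J. \v Spakula and J. Zhang, \emph{Measured expanders}, arXiv:2104.06052.

\bibitem{MN} R. Meyer and R. Nest, \emph{The Baum--Connes conjecture via localisation of categories}, Topology 45 (2006).

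\bibitem{MV} G. Mislin and A. Valette, \emph{Proper group actions and the Baum--Connes conjecture}, Birkh\"auser, 2003.

\bibitem{OW} Y. Ollivier and D. Wise, \emph{Kazhdan groups with infinite outer automorphism group}, Trans. Amer. Math. Soc. 359 (2007).

\bibitem{OAI} OpenAI, \emph{A torsion-free counterexample to reduced Baum--Connes injectivity}, preprint, September 2026, github.com/openai/math.

\bibitem{Os} M. I. Ostrovskii, \emph{Expansion properties of metric spaces not admitting a coarse embedding into a Hilbert space}, arXiv:0903.0607.

\bibitem{STY} G. Skandalis, J.-L. Tu and G. Yu, \emph{The coarse Baum--Connes conjecture and groupoids}, Topology 41 (2002).

\bibitem{Te} R. Tessera, \emph{Coarse embeddings into a Hilbert space, Haagerup property and Poincar\'e inequalities}, arXiv:0802.2541.

\bibitem{TXY} G. Tian, Z. Xie and G. Yu, \emph{Strong relative Novikov conjecture for coarsely embeddable groups}, arXiv:2310.00379.

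\bibitem{TY} G. Tian and G. Yu, \emph{Embedding complexity into the universal Banach space and the strong Novikov conjecture}, arXiv:2605.12930.

\bibitem{Tu} J.-L. Tu, \emph{The gamma element for groups which admit a uniform embedding into Hilbert space}, Oper. Theory Adv. Appl. 153, Birkh\"auser, 2005.

\bibitem{Yu} G. Yu, \emph{The coarse Baum--Connes conjecture for spaces which admit a uniform embedding into Hilbert space}, Invent. Math. 139 (2000).

\end{thebibliography}

\end{document}
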